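\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{definition}{Definition}
\newtheorem*{note}{Note}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proofclaim}{\begin{proof}[Proof of claim]}{\end{proof}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\EQP}{\mathsf{EQP}}
\newcommand{\QFT}{\mathsf{QFT}}
\newcommand{\DJP}{\mathsf{DJ}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\title{A Lower Bound and a Matching Simulation for\\ Exact Quantum Computation with a Fixed Gate Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

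\begin{document}
\maketitle

\begin{abstract}
Many quantum algorithms that never err use gates computed from the input, such as the Fourier transform modulo a given integer. We determine when these gates can be replaced by a fixed finite gate set. The obstruction is the set of primes in the denominators. It forces a circuit that solves the Deutsch--Jozsa problem for all $n$-bit lengths to have bit size $\Omega(2^n)$. We prove that it is the only obstruction, both for query algorithms with arbitrary unitaries and for polynomial-time circuits with Fourier and cyclotomic gates.

The same method solves the abelian hidden subgroup problem in polynomial time, with probability one, over Clifford+$T$. In particular, the discrete logarithm problem is in $\EQP$. The exact algorithm of Mosca and Zalka \cite{MZ04} for this problem needs the group order and gates that depend on it.
\end{abstract}

\section{Introduction}
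The study of quantum speedups began with algorithms that never err. Deutsch and Jozsa \cite{DJ92} distinguished constant functions from balanced ones with certainty, and Bernstein and Vazirani \cite{BV97} defined the class $\EQP$ of problems solvable with certainty in quantum polynomial time. For bounded-error algorithms the choice of a universal gate set is immaterial, because gates can be approximated. An approximation destroys certainty, so exact algorithms have been studied in two different models.

\paragraph{Fixed gate sets.}
In the original model, one finite set of gates serves all inputs. Adleman, DeMarrais and Huang \cite{ADH97} showed that its entries may be taken to be algebraic. Brassard and H{\o}yer \cite{BH97} made Simon's algorithm exact, which raised the same question for the algorithms of Shor \cite{Sho97} and Kitaev \cite{Kit95}. For factoring it was answered in 2026 \cite{OAI26}. To our knowledge, it has remained open for discrete logarithms and for abelian hidden subgroups. When only one of the two answers must be certain, the picture is better understood: Rudolph \cite{Rud24} gave simulations between cyclotomic gate sets, and Grewal and Rudolph \cite{GR26} proved that $\mathsf{QMA}$ has perfect completeness.

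\paragraph{Computed gates.}
In the second model, the gates are computed from the input or from its length \cite{NO02}. Here Mosca and Zalka \cite{MZ04} obtained exact Fourier transforms of every order, and exact discrete logarithms in groups of known order. Imran and Ivanyos \cite{II22} solved the hidden subgroup problem in $\Z_m^k$ using the Fourier transform modulo $m$, and Imran \cite{Imr22} found the order of a group element given a multiple of it. De Beaudrap \cite{dB15} observed that there is no evident way to run the Mosca--Zalka algorithm over a finite gate set. He conjectured that gates computed from the input length already give a class strictly larger than $\EQP$.

\subsection{Our results}
We answer the question of when computed gates can be replaced by fixed ones. Our starting point is Alekseev's lower bound for Polynomial Calculus with extension rule \cite{Ale21}. He evaluates a single refutation at the binary expansion of each prime $p<2^n$ and finds that every such $p$ must divide one of its constants. We evaluate a single quantum circuit at the same points. Let $\DJP_m$ be the Deutsch--Jozsa problem on $2m$ bits. It is solved with one query and the Fourier transform of order $2m$.

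\begin{theorem}\label{thm:intro-lb}
A circuit with algebraic gates that receives $m<2^n$ in binary and solves $\DJP_m$ exactly has bit size $\Omega(2^n)$. Relative to an oracle, no finite gate set is universal for $\EQP$, and de Beaudrap's conjecture holds.
\end{theorem}

Our main results say that nothing else can go wrong. A \emph{Fourier circuit} may use Fourier transforms of any order, and small gates whose entries are rational combinations of roots of unity, all computed from the input.

\begin{theorem}\label{thm:intro-sim}
Suppose that a Boolean function $f$ is computed exactly by polynomial-time Fourier circuits. Then $f$ is computed exactly by polynomial-time Clifford+$T$ circuits if and only if $2^{q(|w|)}f(w)$ is a $\mathsf{GapP}$ function for some polynomial $q$. This holds relative to every oracle.
\end{theorem}

The condition says that $f$ is \emph{some} explicit exponential sum with no odd prime in its denominators. The sum need not come from a quantum algorithm. For example, every language in $\mathsf{UP}$ satisfies the condition.

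In the query model we can allow arbitrary unitaries and treat every finite gate set $\G$ that contains Clifford+$T$. Let $Q_E(f)$ be the exact quantum query complexity of $f$, and let $Q_\G(f)$ be the same measure for circuits over $\G$. Let $\deg_\G(f)$ be the least degree of a rational polynomial that agrees with $f$ on its domain and has only the primes of $\G$ (Definition~\ref{def:gates}) in its denominators.

\begin{theorem}\label{thm:intro-query}
For every partial Boolean function $f$, the measure $Q_\G(f)$ equals $\max\{Q_E(f),\frac12\deg_\G(f)\}$ up to a factor of $12$.
\end{theorem}

Finally, we show that hidden subgroups need no odd primes, even when no multiple of the group exponent is known.

\begin{theorem}[Informal]\label{thm:intro-hsp}
The abelian hidden subgroup problem, and hence order finding and the discrete logarithm problem, can be solved with probability one by polynomial-time Clifford+$T$ circuits.
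\end{theorem}

The congruence behind Theorem~\ref{thm:intro-lb} is of a known kind. Related degree bounds appear in Heged\H{u}s \cite{Heg10} and in the oracle separations of de Graaf and Valiant \cite{dGV02}. Spakowski, Thakur and Tripathi \cite{STT05} used divisibility by many primes to separate counting classes. We do not prove de Beaudrap's conjecture without an oracle; that would separate $\mathsf{P}$ from $\mathsf{PSPACE}$.

Most of the work is in the simulations. We approximate the algorithm, write its error as an explicit sum of tiny terms, and cancel the error in a branch that guesses a term uniformly. Repairing a computation by uniform guesses is an idea from the exact factoring algorithm \cite{OAI26}. There it is applied to probabilities, and it relies on an output that can be verified classically. We apply it to amplitudes. Signed sums then become available, and inclusion--exclusion can replace verification. This matters because there is in general no short classical certificate that a hidden subgroup has been found in full.

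\subsection{Organization of the paper}
Section~\ref{sec:prelim} defines the two models. Section~\ref{sec:lb} proves Theorem~\ref{thm:intro-lb}. Section~\ref{sec:sim} shows how to remove unwanted primes from an algorithm and proves Theorems~\ref{thm:intro-sim} and~\ref{thm:intro-query}. Section~\ref{sec:hsp} treats hidden subgroups. One gate construction is deferred to the Appendix.

\section{Preliminaries}\label{sec:prelim}
We write $e(\varphi)=e^{2\pi\iu\varphi}$, and $[\,\cdot\,]$ for the indicator of a condition. Elements of $\D=\Z[\frac12,\iu]$ are called \emph{dyadic}. The word \emph{computable} means computable exactly in deterministic polynomial time, with access to the oracle if there is one. Precision parameters are given in unary. For promise problems, identities that involve $f$ are required only under the promise.

An oracle gate maps $\ket{j,\beta}$ to $\ket{j,\beta\oplus x_j}$. A controlled query costs one query: when the control is off, use a qubit in the state $\ket{+}$ as the target. A circuit $C$ computes a bit $f$ \emph{exactly} if measuring its output qubit gives $f$ with probability one. Equivalently, $\bra{0}C^\dagger ZC\ket{0}=(-1)^f$, where $Z$ acts on the output qubit.

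\begin{definition}[Gate set and its primes]\label{def:gates}
A \textbf{gate set} $\G$ is a finite set of complex unitaries on qubits that contains the Clifford+$T$ gates. Circuits over $\G$ may also use inverses and controlled versions of these gates, and oracle gates. Let $R(\G)$ be the ring generated by the entries of the gates and their complex conjugates. The set of \textbf{primes of $\G$} is
\[
S(\G)=\{p \text{ prime}: 1/p\in R(\G)\}.
\]
The class $\EQP_\G$ consists of the languages decided exactly by polynomial-time uniform circuits over $\G$, and $\EQP$ is the union of these classes.
\end{definition}

\begin{note}
Every unitary on qubits with entries in $\Z[\frac1{\sqrt2},\iu]$ has an exact Clifford+$T$ circuit with one clean ancilla \cite{GS13}. So Toffoli gates are available, and controls add nothing to Clifford+$T$, whose only prime is $2$. Since all gates can be controlled, one uniform circuit over $\G$ can execute any circuit over $\G$ whose description is held in a register. It therefore does not matter whether such circuits are printed from the input or from its length.
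\end{note}

\begin{definition}[Fourier circuit]
A \textbf{Fourier circuit} consists of the following gates.
\begin{itemize}
\item Oracle gates.
\item Unitaries on at most three qubits. Each entry is written as a sum of \textbf{terms} $q\cdot e(\varphi)$, with rational $q$ and $\varphi$ in binary.
\item The transform $\QFT_m=m^{-1/2}\big(e(jk/m)\big)_{0\le j,k<m}$ and its inverse, with $m$ in binary. It may be applied only to a register whose state is supported on $\{0,\dots,m-1\}$.
\end{itemize}
A function $f$ has \textbf{exact Fourier circuits} if a polynomial-time algorithm, given $w$, prints a Fourier circuit that computes $f(w)$ exactly.
\end{definition}

\begin{definition}[Dyadic sum]
A function $X(w)$ is a \textbf{dyadic sum} if $X(w)=\sum_{y\in\{0,1\}^\ell}X_y(w)$, where $\ell$ is polynomial in $|w|$ and $X_y(w)\in\D$ is computable from $(w,y)$.
\end{definition}

A $\mathsf{GapP}$ function \cite{FFK94} is a sum of this form with integer terms. Taking real parts and clearing powers of two, we see that the condition of Theorem~\ref{thm:intro-sim} holds if and only if $(-1)^f$ is a dyadic sum.

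\section{Lower bound}\label{sec:lb}
The hard instance is the following.

\begin{definition}[Deutsch--Jozsa problem $\DJP_m$]
The oracle holds a string $x\in\{0,1\}^{2m}$ of Hamming weight $0$ or $m$. The answer is $0$ in the first case and $1$ in the second.
\end{definition}

\begin{theorem}\label{thm:prime}
Let $m$ be a power of a prime $p$. Suppose that a circuit solves $\DJP_m$ exactly with fewer than $m/2$ queries. Then $1/p$ lies in the ring $R$ generated by the entries of its gates and their conjugates.
\end{theorem}

\begin{proof}
We use the polynomial method \cite{BBCMW01}. The entries of an oracle gate are integer polynomials in $x$ of degree at most one. So the acceptance probability is a multilinear polynomial $P\in R[x]$ of degree less than $m$. Its constant term is $P(0)=0$.

Sum $P$ over all $x$ of weight $m$ with $x_{2m}=0$. By exactness, the result is $\binom{2m-1}{m-1}$. A monomial of degree $j$ that avoids $x_{2m}$ equals one on $\binom{2m-1-j}{m-1}$ of these strings. By Lucas' theorem, $\binom{u}{m-1}$ is $1$ modulo $p$ if $u\equiv-1\pmod m$, and $0$ modulo $p$ otherwise. Hence every monomial with $1\le j<m$ contributes an element of $pR$, while the total is an integer congruent to $1$ modulo $p$. Thus $1\in pR$.
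\end{proof}

The \emph{bit size} of a circuit with algebraic gates is the number of its gates plus the total bit length of the minimal polynomials over $\Z$ of the entries of its non-oracle gates.

\begin{theorem}\label{thm:lb}
\begin{enumerate}
\item For every gate set $\G$, the set $S(\G)$ is finite. If $m$ is a power of a prime outside $S(\G)$, then $Q_\G(\DJP_m)\ge m/2$.
\item A circuit with algebraic gates that receives $m$ in binary and solves $\DJP_m$ exactly for all $m<2^n$ has bit size $\Omega(2^n)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that the generators of a ring become algebraic integers when multiplied by a positive integer $D$. If the ring contains $1/p$, then some $D^j/p$ is a rational algebraic integer, and so $p$ divides $D$.

The $\Q$-algebra generated by $R(\G)$ is finitely generated. By the Nullstellensatz it has a homomorphism into $\overline{\Q}$, which fixes each $1/p$. Applying the observation to the image of $R(\G)$ shows that $S(\G)$ is finite. The query bound is Theorem~\ref{thm:prime}.

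For the second part, we may assume that the circuit makes at most $2^{n-2}$ queries. Let $D$ be the product of the leading coefficients of the minimal polynomials of all entries. Run the circuit with $m=p$, for a prime $2^{n-1}<p<2^n$. Theorem~\ref{thm:prime} and the observation show that $p$ divides $D$. The same $D$ serves all these primes, so $\log D=\Omega(2^n)$ by the prime number theorem.
\end{proof}

A deterministic algorithm solves $\DJP_m$ with $m+1$ queries. So for $m=3^n$, exact Clifford+$T$ circuits gain at most a constant factor.

\begin{corollary}\label{cor:oracle}
There is an oracle $A$ such that $\EQP^A_\G\ne\EQP^A$ for every gate set $\G$. Moreover, some language outside $\EQP^A$ is decided exactly by polynomial-time uniform oracle circuits whose gates are computed from the input length.
\end{corollary}

\begin{proof}
The oracle holds an instance $A_{a,n}$ of $\DJP_{a^n}$ for all $a\ge2$ and $n\ge1$. Let $L$ be the set of words $1^a01^n$ whose instance has answer $1$, and let $L_p$ be the part of $L$ with $a=p$. The Deutsch--Jozsa algorithm needs only Clifford+$T$ and $\QFT_a$, extended by the identity to a gate on qubits. So $L_p\in\EQP^A$, and $L$ is decided with the gates $\QFT_a$ for $a$ up to the input length.

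Enumerate the triples consisting of an algebraic gate set $\G$, a polynomial-time uniform circuit family over $\G$, and a prime $p\notin S(\G)$. For each triple, take $n$ so large that $A_{p,n}$ is still unset and the circuit for $1^p01^n$ makes fewer than $p^n/2$ queries. Set to zero the finitely many other unset instances that this circuit can reach. By Theorem~\ref{thm:prime}, we can then choose $A_{p,n}$ so that the circuit errs with positive probability. In the limit, $L_p\notin\EQP^A_\G$ whenever $\G$ is algebraic and $p\notin S(\G)$. In particular, $L\notin\EQP_\G^A$.

Other gate sets reduce to algebraic ones, as in \cite{ADH97}. The rational polynomials that vanish on the real and imaginary parts of the entries of $\G$ form a finitely generated ideal with a real zero. By Tarski's transfer principle, the ideal has a real algebraic zero. Unitarity and exactness on each input are equations from this ideal. Hence $\EQP_\G^A\subseteq\EQP^A_{\G'}$ for some algebraic $\G'$.
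\end{proof}

\section{Connection between computed gates and fixed gate sets}\label{sec:sim}
We manipulate amplitudes with linear combinations of unitaries \cite{CW12} and oblivious amplitude amplification \cite{BCCKS14}. Rudolph \cite{Rud24} used these tools for simulations with one-sided error.

\begin{definition}
A circuit $W$ \textbf{encodes} a matrix $M$ if $(\bra{0}\otimes I)W(\ket{0}\otimes I)=M$, where $\ket0$ is the all-zero state of the ancillas. A family $M_w$ is \textbf{encodable} if a polynomial-time algorithm, given $w$, prints a Clifford+$T$ oracle circuit that encodes $M_w$. Scalars are $1\times1$ matrices.
\end{definition}

\begin{lemma}\label{lem:closure}
\begin{enumerate}
\item Encodable families are closed under adjoints, controls, products of polynomially many factors, and averages $2^{-\ell}\sum_{y\in\{0,1\}^\ell}M_{w,y}$ with $\ell$ polynomial.
\item A diagonal matrix with computable dyadic entries is encodable if the entries lie in $[-1,1]$, or if they have modulus at most $\frac12$.
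\item If $\pi$ is a computable partial injection with computable domain and inverse, then the matrix $\sum_u\ket{\pi(u)}\bra{u}$ is encodable.
\item If $M$ is encodable, then so is $\Phi(M)=4MM^\dagger M-3M$, with three uses of the encoding or its inverse.
\item If $(-1)^f/2$ is encodable, then $f$ can be computed exactly with three such uses.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Invert, control or concatenate the circuits, with fresh ancillas for each factor. For an average, put $y$ in uniform superposition, execute the circuit for $M_{w,y}$, and apply Hadamard gates to $y$ again.

(2) A number $j/2^\ell\in[-1,1]$ is the average, over $0\le y<2^{\ell+1}$, of the sign that is positive exactly when $y<2^\ell+j$. A complex number $z$ is the average of $2\operatorname{Re}z$ and $\iu\cdot2\operatorname{Im}z$.

(3) Flip an ancilla if $u$ is outside the domain. Write $\pi(u)$ in a fresh register, erase $u$ using $\pi^{-1}$, and swap the registers.

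(4) Let $\Pi$ project the ancillas on $\ket0$. Expanding $W(2\Pi-I)W^\dagger(2\Pi-I)W$, we find that it encodes $4MM^\dagger M-2M-2M+M$.

(5) We have $\Phi(-(-1)^f/2)=(-1)^f$. A circuit that encodes this scalar maps $\ket0$ to $(-1)^f\ket0$. Control it by a qubit in the state $\ket+$, and apply a Hadamard gate to that qubit.
\end{proof}

Suppose that $VV^\dagger V=V$ and $x\in[-1,1]$. By the triple angle formula, the $J$-th iterate of $\Phi$ satisfies $\Phi^J(xV)=\cos(3^J\arccos x)V$. Put $x_J=\cos(2\pi u/3^J)$, where $u$ is the integer nearest to $3^J/4$. Then
\begin{equation}\label{eq:amplify}
|x_J|\le\pi/3^J\qquad\text{and}\qquad\Phi^J(x_JV)=V.
\end{equation}

We begin with the query model, where the constructions of Lemma~\ref{lem:closure} can be used over any gate set and with no bound on time.

\begin{theorem}\label{thm:query}
Let $\G$ be a gate set, let $f$ be a partial Boolean function on $\{0,1\}^N$, and let $d=\max\{2Q_E(f),\deg_\G(f)\}$. Then $d/2\le Q_\G(f)\le6d$.
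\end{theorem}

\begin{proof}
Let $\Lambda=R(\G)\cap\Q$. A ring that contains a reduced fraction $u/v$ also contains $1/v$. So $\Lambda$ consists of the rationals whose denominators have prime factors only in $S(\G)$. It is a principal ideal domain.

\emph{Lower bound.} A circuit over $\G$ with $t$ queries gives a polynomial over $R(\G)$ of degree at most $2t$ that agrees with $f$. Let $E$ be the $\Lambda$-module generated by $1$ and the coefficients. Since $E\cap\Q=\Lambda$, the finitely generated module $E/\Lambda$ is torsion-free, and hence free. So there is a $\Lambda$-linear map $E\to\Lambda$ that fixes $1$. Applying it to the coefficients gives $\deg_\G(f)\le2t$. Also $Q_E(f)\le t$.

\emph{Upper bound.} We first note two facts.
\begin{itemize}
\item Every $r=u/v\in\Lambda$ with $|r|\le\frac12$ can be encoded over $\G$. Indeed, $1/v$ is an integer polynomial in gate entries and their conjugates, each of which can be encoded. So $\gamma=2^{-j}/v$ can be encoded for some $j$. Choose a dyadic $r_0\in[-1,1]$ with $|2r-r_0|\le\gamma$. Then $r_1=(2r-r_0)/\gamma$ is a dyadic number in $[-1,1]$, and $r$ is the average of $r_0$ and $r_1\gamma$.
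\item Every unitary $U$ is a limit of dyadic matrices that can be encoded. Indeed, a dyadic matrix $M$ with small enough entries is an average of encodable multiples of the matrices $\ket{a}\bra{b}$. Take $J$ large and $M$ close to $x_JU$. By \eqref{eq:amplify}, $\Phi^J(M)$ is close to $U$.
\end{itemize}
Let $C$ be an exact algorithm with $t=Q_E(f)$ queries. Then $a(x)=\bra0C^\dagger ZC\ket0$ is a real multilinear polynomial of degree at most $d$ that equals $(-1)^f$ on the domain of $f$. Some polynomial $P_0$ over $\Lambda$ has the same properties. The difference $a-P_0$ solves a homogeneous linear system over $\Z$, so it is a real combination of integer solutions. Round the coefficients of this combination to dyadic numbers. We obtain a polynomial $P$ over $\Lambda$, as close to $a$ as we wish, that has degree at most $d$ and equals $(-1)^f$ on the domain.

Now replace the unitaries of $C$ by dyadic approximations. With $2t$ queries, we encode a real dyadic polynomial $\tilde a$ of degree at most $2t$, as close to $a$ as we wish. We can thus ensure that
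\[
P(x)-\tilde a(x)=\sum_{|I|\le d}c_I\prod_{j\in I}(-1)^{x_j},\qquad c_I\in\Lambda,\quad |c_I|\le2^{-N-1}.
\]
This is an average over the $2^N$ sets $I$, with coefficients $2^Nc_I$, and it can be encoded with $d$ controlled queries. Averaging it with $\tilde a$ encodes $P/2$. By Lemma~\ref{lem:closure}(5), $Q_\G(f)\le3(2t+d)\le6d$.
\end{proof}

\begin{note}
A total function has a unique multilinear polynomial, and its coefficients are integers. So for total functions, Clifford+$T$ circuits need at most $12\,Q_E(f)$ queries.
\end{note}

In polynomial time we cannot solve this linear system, and the error has to be written down explicitly. Its terms will have odd denominators. They may also depend on a string $h$ that the algorithm does not know.

\begin{definition}
Let $h$ be a string determined by $w$ and the oracle. A quantity $X(w,b)$ is \textbf{$b$-small given $h$} if $X=2^{-\ell}\sum_{y\in\{0,1\}^\ell}X_y$, where
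\begin{itemize}
\item $\ell$ is a polynomial in $|w|$ and $b$,
\item $X_y\in\Q(\iu)$ is computable from $(w,1^b,h,y)$, and $|X_y|\le2^{-b}$,
\item a positive integer $\delta$ with $\delta X_y\in\Z[\iu]$ for all $y$ is computable from $(w,1^b,h)$.
\end{itemize}
\end{definition}

A sum of at most four $(b+2)$-small quantities is $b$-small. The next lemma removes the odd primes from such an error.

\begin{lemma}\label{lem:complete}
Suppose that the following hold for a string $h$ whose length is a polynomial in $|w|$.
\begin{enumerate}
\item $(-1)^f$ is a dyadic sum.
\item $[h'=h]$ is a dyadic sum, as a function of $(w,h')$.
\item There is an encodable scalar $a(w,1^b)$ such that $\Delta=(-1)^f-a$ is $b$-small given $h$.
\end{enumerate}
Then $f$ is computed exactly by polynomial-time Clifford+$T$ circuits.
\end{lemma}

\begin{proof}
Write $\mathbb{E}$ for the uniform average over binary strings of the appropriate length. After rescaling, the second hypothesis gives computable dyadic numbers $I_{h',z}$ with
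\[
\mathbb{E}_z\,I_{h',z}=2^{|h|}[h'=h].
\]
They are bounded in modulus by $2^B$, where $B$ is polynomial in $|w|$. Fix $b=B+2$.

Expand the circuit for $a$ as a sum over computation paths. The weight of each path is a computable element of $\D\oplus\D\,e(1/8)$. Since $a\in\Q(\iu)$, the second components sum to zero, so $a$ is a dyadic sum. We therefore have two expressions for the error:
\[
\Delta=\mathbb{E}_y\,X_y(h)=\mathbb{E}_u\,Y_u.
\]
The numbers $X_y(h)$ are small, but have the denominator $\delta(h)$. The numbers $Y_u$ are dyadic, but are bounded only by some $2^{B'}$ with $B'$ polynomial.

For an arbitrary $h'$, run the algorithms for $\delta$ and $X_y$ with $h'$ in place of $h$, under their time bounds. Replace an invalid $\delta(h')$ by $1$. Replace $X_y(h')$ by $0$ if it is invalid or violates the conditions on its modulus or denominator. Put
\[
\mu(h')=\frac{\delta(h')}{2^c}\left\lfloor\frac{2^c}{\delta(h')}\right\rfloor,\qquad\text{where } c=\lceil\log_2\delta(h')\rceil+B'+b.
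\]
Then $0\le1-\mu(h')\le2^{-B'-b}$. Both $\mu(h')X_y(h')$ and $(1-\mu(h'))Y_u$ are dyadic and have modulus at most $2^{-b}$. Moreover,
\[
\Delta=\mu(h)\Delta+(1-\mu(h))\Delta
=\mathbb{E}_{h',z,y,u}\;I_{h',z}\Big(\mu(h')X_y(h')+(1-\mu(h'))Y_u\Big),
\]
because the average over $z$ cancels every $h'\ne h$. The right side is an average of computable dyadic numbers of modulus at most $2^{B+1-b}=\frac12$. So $\Delta$ is encodable, and so is $(a+\Delta)/2=(-1)^f/2$. Lemma~\ref{lem:closure}(5) finishes the proof.
\end{proof}

We also need to round roots of unity without disturbing the sums that vanish.

\begin{lemma}\label{lem:roots}
For an integer $d\ge2$ in binary and a precision $c$, there is a computable function $\tilde e_d:\Q/\Z\to2^{-c-2}\Z[\iu]$ such that, for all $\varphi$,
\[
|\tilde e_d(\varphi)-e(\varphi)|\le2^{-c}\qquad\text{and}\qquad\sum_{u=0}^{d-1}\tilde e_d(\varphi+u/d)=0.
\]
\end{lemma}

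\begin{proof}
From the reduced representative of $\varphi$ in $[0,1)$, compute a number $\Psi(\varphi)\in2^{-c-2}\Z[\iu]$ within $2^{-c-1}$ of $e(\varphi)/(e(1/d)-1)$. Put $\tilde e_d(\varphi)=\Psi(\varphi+1/d)-\Psi(\varphi)$. The sum telescopes.
\end{proof}

\begin{theorem}\label{thm:sim}
Relative to any oracle, $f$ is computed exactly by polynomial-time Clifford+$T$ circuits if and only if $f$ has exact Fourier circuits and $(-1)^f$ is a dyadic sum.
\end{theorem}

\begin{proof}
A Clifford+$T$ circuit $C$ is a Fourier circuit. If it is exact, then the path expansion from the proof of Lemma~\ref{lem:complete} shows that $\bra0C^\dagger ZC\ket0$ is a dyadic sum.

For the converse, let $C$ be the Fourier circuit for $w$. Let $N$ be the product of all orders $m$ and all denominators of the angles $\varphi$ in $C$. Let $h$ be the sorted prime factorization of $N$, padded to a fixed length. The predicate $[h'=h]$ is computable, since primality is in $\mathsf{P}$ \cite{AKS04}. It remains to check the third hypothesis of Lemma~\ref{lem:complete}. Let $c$ be a precision parameter. Below, $\mathrm{poly}$ denotes polynomials in $|w|$ that do not depend on $c$.

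Extend each $\QFT_m$ by zero outside $\{0,\dots,m-1\}$; this does not change $C\ket0$. Let $V_1,\dots,V_s$ be the factors of $C^\dagger ZC$. Each satisfies $V_jV_j^\dagger V_j=V_j$. Write $V_j=\kappa_j\widehat V_j$, where $\kappa_j=m^{-1/2}$ for a Fourier gate and $\kappa_j=1$ otherwise. Every entry of $\widehat V_j$ is a computable sum of terms $q\cdot e(u/N)$.

\begin{claim}\label{cla:gate}
Let $\gamma$ be rational with $|\gamma|\le2^{-23}\kappa_j$. There is an encodable matrix obtained from $\gamma\widehat V_j$ by replacing each term of each entry with a computable dyadic number within $2^{-c}$ of it.
\end{claim}

\begin{proofclaim}
See the Appendix.
\end{proofclaim}

Fix a constant $J$ with $\pi/3^J<2^{-24}$. Choose rationals $\gamma_j$ with $|\gamma_j/\kappa_j-x_J|\le2^{-c}$, and let $M_j$ be the matrices given by the claim. The scalar
\[
a=\bra0\Phi^J(M_s)\cdots\Phi^J(M_1)\ket0
\]
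is encodable. Since $\Phi(\gamma\widehat V_j)=(4\gamma^3\kappa_j^{-2}-3\gamma)\widehat V_j$, we have $\Phi^J(\gamma_j\widehat V_j)=\gamma_j'\widehat V_j$ for a computable rational $\gamma_j'$. By \eqref{eq:amplify}, $\gamma_j'/\kappa_j=1+O(2^{-c})$. Therefore
\begin{equation}\label{eq:ideal}
\bra0\Phi^J(\gamma_s\widehat V_s)\cdots\Phi^J(\gamma_1\widehat V_1)\ket0=\rho\,(-1)^f,\qquad\rho=\prod_j\gamma'_j/\kappa_j=1+O(s2^{-c}).
\end{equation}
The number $\rho$ is rational, because each Fourier gate occurs in both $C$ and $C^\dagger$.

The expression $\Phi^J(M)$ is a fixed integer combination of words in $M$ and $M^\dagger$ of length at most $3^J$. Expand $a$ and \eqref{eq:ideal} in the same way: choose a word for each factor, all intermediate basis states, and one term from each entry. The choices are indexed by strings $y$ of length $\mathrm{poly}$, and invalid strings contribute zero. We get
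\[
a=\sum_ya_y,\qquad \rho\,(-1)^f=\sum_yq_y\,e(u_y/N),\qquad|a_y-q_y\,e(u_y/N)|\le2^{\mathrm{poly}-c}.
\]
Here $a_y\in\D$, $q_y\in\Q$ and $u_y\in\Z$ are computable, and $|q_y|\le2^{\mathrm{poly}}$.

Next we make the second sum rational. By the Chinese remainder theorem, $u/N$ is uniquely a sum $\sum_{p\mid N}\varphi_p$ in $\Q/\Z$ in which the denominator of $\varphi_p$ is a power of $p$. Define
\[
\lambda(e(u/N))=\prod_{p\mid N}\frac{\tilde e_p(\varphi_p)}{\tilde e_p(0)}.
\]
This number is computable given $h$, and it lies within $2^{\mathrm{poly}-c}$ of $e(u/N)$.

The $\Q$-linear relations among the $N$-th roots of unity are spanned by the relations $\sum_{v<p}e(u/N+v/p)=0$ with $p\mid N$. (For prime powers this is the formula for the cyclotomic polynomial, and $\Q(e(1/N))$ is the tensor product of the prime-power fields.) Adding $v/p$ changes only $\varphi_p$, so $\lambda$ respects these relations by Lemma~\ref{lem:roots}. Thus $\lambda$ extends to a $\Q$-linear map with $\lambda(1)=1$. Applying it to the expansion of $\rho\,(-1)^f$ gives
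\[
(-1)^f-a=(1-\rho)(-1)^f+\sum_y\big(q_y\,\lambda(e(u_y/N))-a_y\big).
\]
On the right, substitute the dyadic sum for $(-1)^f$. We obtain $2^{\mathrm{poly}}$ summands, each of modulus at most $2^{\mathrm{poly}-c}$.

For a common denominator, multiply the denominators of all $\gamma_j$ and of all coefficients in $C$, and raise the result to the power $3^Js$. Then multiply by the denominator of $\rho$, by the norms of the Gaussian integers $2^{c+2}\tilde e_p(0)$, and by a power of two. Hence $(-1)^f-a$ is $b$-small given $h$ when $c=b+\mathrm{poly}$, and Lemma~\ref{lem:complete} applies.
\end{proof}

\section{Exact algorithm for abelian hidden subgroups}\label{sec:hsp}

\begin{definition}
A function $F:\Z^k\to\{0,1\}^n$ \textbf{hides} a subgroup $H\le\Z^k$ if $F(v)=F(v')$ holds exactly when $v-v'\in H$.
\end{definition}

The index of $H$ is then at most $2^n$. A function on $\Z_{m_1}\times\dots\times\Z_{m_k}$ is a special case, since it lifts to $\Z^k$.

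\begin{theorem}\label{thm:hsp}
There are uniform Clifford+$T$ circuits of size polynomial in $k$ and $n$ that, given an oracle for a function $F:\Z^k\to\{0,1\}^n$ hiding $H$, output the Hermite normal form basis of $H$ with probability one.
\end{theorem}

\begin{proof}
Let $\mathcal{P}$ be the set of subgroups of $\Z^k$ of index at most $2^n$. We identify a subgroup with its Hermite normal form, a $k\times k$ matrix of integers between $0$ and $2^n$. Membership, sums, indices and annihilators can be computed in polynomial time from Hermite and Smith normal forms \cite{KB79}. Let $r$ be the index of $H$. The group
\[
H^\perp=\{\theta\in(\Q/\Z)^k:\theta\cdot v=0\text{ for all }v\in H\}
\]
has $r$ elements. Their coordinates are multiples of $1/r$, so given $H$ each is described by $kn$ bits.

It is enough to compute each output bit exactly. Fix a position, and let $g(K)=\pm1$ represent the bit of $K\in\mathcal{P}$ in that position. We apply Lemma~\ref{lem:complete} with $(-1)^f=g(H)$ and $h=H$.

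\begin{claim}\label{cla:chains}
Both $g(H)$ and $[H'=H]$ are dyadic sums.
\end{claim}

\begin{proofclaim}
We use M\"obius inversion in Philip Hall's form. For every function $\psi$ on $\mathcal{P}$ and every $K\in\mathcal{P}$,
\begin{equation}\label{eq:chains}
\psi(K)=\sum_{K_0\subsetneq\dots\subsetneq K_j}(-1)^j\,\psi(K_0)\,[K_j\subseteq K],
\end{equation}
where the sum is over all nonempty chains in $\mathcal{P}$. Indeed, appending or deleting $K$ at the top pairs off the contributing chains with opposite signs, except for the chain that consists of $K$ alone.

A chain has at most $n+1$ members, so it has a unique description of a fixed length $\ell_0=\mathrm{poly}(k,n)$. To test $K_j\subseteq H$, check that $F(v)=F(0)$ for each basis vector $v$ of $K_j$. Now take $K=H$, and let $\psi$ be $g$ or the indicator of $H'$.
\end{proofclaim}

\noindent\textbf{The bounded-error circuit.} We use Kitaev's phase estimation \cite{Kit95}, with $t$ independent rounds and an odd repetition parameter $R$. A round has one qubit for each index $j=(\alpha,\nu,s,\tau)$ with
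\[
1\le\alpha\le k,\qquad0\le\nu\le2n,\qquad s\in\{0,1\},\qquad1\le\tau\le R.
\]
Let $s_j=s$, and let $v_j$ be $2^\nu$ times the $\alpha$-th unit vector. Prepare the uniform superposition of all bit strings $(x_j)$, and write $F(\sum_jx_jv_j)$ in a fresh register, uncomputing the argument. Apply $\mathrm{diag}(1,-\iu)$ to the qubits with $s_j=1$, and then a Hadamard gate to every qubit $j$. Call the resulting bits $o_j$.

The $R$ qubits of a round that share $(\alpha,\nu,s)$ form a \emph{block}. The \emph{sign} of a block is the majority of its values $(-1)^{o_j}$. We call the sign \emph{wrong} for $\theta\in H^\perp$ if its product with $\operatorname{Re}\big((-\iu)^se(2^\nu\theta_\alpha)\big)$ is at most $-\frac1{10}$. This real part is a cosine for $s=0$ and a sine for $s=1$.

If no sign in a round is wrong for $\theta$, then $\theta$ can be computed from the signs as follows. The two signs for $(\alpha,\nu)$ select a quadrant of $\mathbb{R}/\Z$. Its midpoint $\beta_\nu$ lies within $\frac18+\frac1{2\pi}\arcsin\frac1{10}<\frac16$ of $2^\nu\theta_\alpha$. Start with the estimate $\beta_{2n}$. For $\nu=2n-1,\dots,0$, replace the estimate by whichever of its two halves in $\mathbb{R}/\Z$ is closer to $\beta_\nu$. The correct half is at distance less than $\frac1{12}+\frac16=\frac14$ from $\beta_\nu$, so it is chosen, and the error is halved. The final error is below $2^{-2n}/6$. Since $\theta_\alpha$ has denominator at most $2^n$, continued fractions recover it.

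Let $\sigma$ list the signs of all rounds. The circuit decodes a vector from each round and computes the subgroup $K\le\Z^k$ annihilated by all these vectors. It outputs $G(\sigma)=g(K)$, or $G(\sigma)=1$ if decoding fails or $K\notin\mathcal{P}$. This is a Clifford+$T$ circuit $W$, so the expectation $a=\bra0W^\dagger ZW\ket0$ of its output is encodable.

\begin{claim}
For suitable $t,R=\mathrm{poly}(k,n,b)$, the error $g(H)-a$ is $b$-small given $H$.
\end{claim}

\begin{proofclaim}
We pass from $g(H)$ to $a$ through two intermediate values $a_1$ and $a_2$, and show that each of the three differences is $(b+2)$-small. We choose $t$ first, then $R$, and last a precision $c\ge5$. In all three steps the summands are computable from $H$, and $r^t$ times a power of two is a common denominator.

\smallskip\noindent\textbf{Step 1: the samples may fail to generate $H^\perp$.} Let $\Theta=(\theta^1,\dots,\theta^t)$ be uniform in $(H^\perp)^t$. Let $K(\Theta)\supseteq H$ be the subgroup that it annihilates, and put $a_1=\mathbb{E}_\Theta\,g(K(\Theta))$. A uniform $\theta\in H^\perp$ annihilates $K_j$ with probability $1/|(K_j+H)/H|$. Apply \eqref{eq:chains} to $K(\Theta)$ and to $H$, and subtract:
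\[
a_1-g(H)=\sum_{\substack{K_0\subsetneq\dots\subsetneq K_j\\K_j\not\subseteq H}}\frac{(-1)^j\,g(K_0)}{|(K_j+H)/H|^{t}}.
\]
The order of $(K_j+H)/H$ divides $r$, and here it is at least $2$. So it suffices to take $t=\ell_0+b+2$.

\smallskip\noindent\textbf{Step 2: a sign may be wrong.} From now on, $j$ ranges over the qubits of all rounds. Given $\Theta$, for a qubit $j$ of round $u$, compute from $\theta^u\cdot v_j$ a dyadic number $z_j$ with $|z_j|\le1$ and $|z_j-e(\theta^u\cdot v_j)|\le2^{-c}$. Consider independent classical bits $o_j$ with distribution
\begin{equation}\label{eq:coins}
\Pr[o_j]=\tfrac12\Big(1+(-1)^{o_j}\operatorname{Re}\big((-\iu)^{s_j}z_j\big)\Big).
\end{equation}
Let $P(\Theta,\sigma)$ be the probability that their block signs are $\sigma$. It is a product of binomial tails, so it is dyadic and computable. Put $a_2=\mathbb{E}_\Theta\sum_\sigma P(\Theta,\sigma)G(\sigma)$. Since $\sum_\sigma P(\Theta,\sigma)=1$,
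\[
a_2-a_1=r^{-t}\sum_{\Theta,\sigma}P(\Theta,\sigma)\big(G(\sigma)-g(K(\Theta))\big).
\]
A summand vanishes unless some sign in $\sigma$ is wrong for the corresponding $\theta^u$. The bits of that block have bias at least $\frac1{10}-2^{-c}\ge\frac1{20}$ against the sign. By Hoeffding's inequality, $P(\Theta,\sigma)\le\exp(-R/800)$. The pair $(\Theta,\sigma)$ is described by $\ell_1=tk(5n+2)$ bits, and this number does not depend on $R$. So it suffices to take $R\ge800(\ell_1+b+3)$.

\smallskip\noindent\textbf{Step 3: the quantum bits differ from the classical ones.} Let $q$ be the number of qubits $j$. For $x,x',o\in\{0,1\}^q$, put
\[
\omega(x,x',o)=4^{-q}\,G(\sigma(o))\prod_j\big((-1)^{o_j}(-\iu)^{s_j}\big)^{x_j-x'_j},\qquad D^u=\sum_{j\text{ in round }u}(x_j-x_j')v_j.
\]
Expanding the squared norms of the final state of $W$, and using that $F$ hides $H$, gives
\[
a=\sum_{x,x',o}\omega(x,x',o)\prod_{u=1}^t[D^u\in H].
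\]
For $v\in\Z^k$, let $d$ be the order of $v$ modulo $H$. For $\theta\in H^\perp$, put $\chi(\theta,v)=1$ if $d=1$, and $\chi(\theta,v)=\tilde e_d(\theta\cdot v)$ otherwise. As $\theta$ ranges over $H^\perp$, the product $\theta\cdot v$ takes each multiple of $1/d$ equally often. By Lemma~\ref{lem:roots}, $\mathbb{E}_\theta\,\chi(\theta,v)=[v\in H]$ holds exactly. Hence
\begin{equation}\label{eq:quantum}
a=r^{-t}\sum_{\Theta,x,x',o}\omega(x,x',o)\prod_u\chi(\theta^u,D^u).
\end{equation}
Write $z^{(1)}=z$, $z^{(0)}=1$ and $z^{(-1)}=\bar z$. Then also
\begin{equation}\label{eq:classical}
a_2=r^{-t}\sum_{\Theta,x,x',o}\omega(x,x',o)\prod_jz_j^{(x_j-x_j')},
\end{equation}
because the sum over $(x,x')$ factors over the qubits, and the factor of qubit $j$ is \eqref{eq:coins}.

The products in \eqref{eq:quantum} and \eqref{eq:classical} are both within $O(q2^{-c})$ of $\prod_ue(\theta^u\cdot D^u)$. Subtracting the two sums termwise writes $a-a_2$ as at most $2^{tkn+3q}$ summands of modulus $O(q2^{-c})$. So it suffices to take $c=tkn+4q+b+O(1)$.
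\end{proofclaim}

All three hypotheses of Lemma~\ref{lem:complete} hold, and the theorem follows.
\end{proof}

\begin{corollary}
Let a finite abelian group have unique $n$-bit names for its elements, a known identity, and a multiplication that is computable in polynomial time or given by an oracle. Then orders and discrete logarithms in the group can be computed with probability one by uniform Clifford+$T$ circuits of size polynomial in $n$. The order of the group need not be given.
\end{corollary}

\begin{proof}
Given $g_1$ and $g_2$, apply Theorem~\ref{thm:hsp} to $F(v_1,v_2)=g_1^{v_1}g_2^{v_2}$. The circuits evaluate $F$ only at nonnegative vectors, where repeated squaring computes it. The order of $g_1$ is the least $x>0$ with $(x,0)\in H$, and $g_1^x=g_2$ holds exactly when $(x,-1)\in H$. Both questions are answered in polynomial time from the basis of $H$.
\end{proof}

In particular, the bits of the discrete logarithm in finite fields and on elliptic curves are computable in $\EQP$.

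\section*{Open Problems}
\begin{enumerate}
\item Theorem~\ref{thm:query} allows arbitrary unitaries, whereas Theorem~\ref{thm:sim} uses the known relations among roots of unity. Does Theorem~\ref{thm:sim} extend to arbitrary algebraic gates computed from the input?
\item Can the factor $12$ in Theorem~\ref{thm:intro-query} be replaced by $1+o(1)$ for total functions?
\end{enumerate}

\small
\normalsize

\appendix
\section*{Appendix}

\begin{proof}[Proof of Claim~\ref{cla:gate}]
We omit the index of the gate. There are three cases.

\smallskip\noindent\textbf{Case 1:} $V$ is an oracle gate. Multiply it by a dyadic approximation of $\gamma$.

\smallskip\noindent\textbf{Case 2:} $V$ acts on at most three qubits, say exactly three. Round the terms finely enough that the entries of the resulting matrix $M$ have modulus at most $2^{-7}$. Then $M$ is the average of the $64$ matrices $64M_{ab}\ket a\bra b$, which are encodable by Lemma~\ref{lem:closure}.

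\smallskip\noindent\textbf{Case 3:} $V=\QFT_m$; for the inverse, take adjoints. Let $Q=2^q$ be the least power of four with $Q\ge m$. By adding an ancilla if necessary, we may assume that the register has $q$ qubits.

We first approximate $\QFT_Q$. Its standard circuit consists of swaps, $O(q^2)$ gates $\mathrm{diag}(1,1,1,z)$ with $|z|=1$, and one Hadamard gate on each qubit. Replace each $z$ by $\Phi(-z')$, where $z'$ is a dyadic approximation of $z/2$ with $|z'|\le\frac12$. This scalar is encodable and is close to $\Phi(-z/2)=z$. Each qubit meets only one Hadamard gate, so a single path joins each input to each output. Every entry of the resulting encodable matrix is therefore $\pm2^{-q/2}$ times a product of some of the new scalars. These entries are computable and dyadic, and they approximate those of $\QFT_Q$ to any required precision.

We pass from $Q$ to $m$ by a Taylor expansion, as in classical algorithms for nonuniform Fourier transforms \cite{AD96}. For $j<m$, write $jQ/m=y_j+\eta_j$ with $y_j\in\Z$ and $0\le\eta_j<1$. Since $Q\ge m$, the map $j\mapsto y_j$ is injective, and its inverse is computable. For $j,k<m$,
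\[
\gamma\,e(jk/m)=\gamma\,e(y_jk/Q)\,e(\eta_jk/Q)=\sum_{\nu\ge0}2^{-\nu-1}\,\alpha_\nu\;\eta_j^\nu\;(\QFT_Q)_{y_j,k}\;(k/Q)^\nu,
\]
where $\alpha_\nu=2\gamma\sqrt Q\,(4\pi\iu)^\nu/\nu!$. From $Q<4m$, $|\gamma|\le2^{-23}m^{-1/2}$ and $\exp(4\pi)<2^{19}$ we get $|\alpha_\nu|\le\frac14$.

Apart from its weight $2^{-\nu-1}$, the $\nu$-th summand is a product of the scalar $\alpha_\nu$, a diagonal matrix, the partial injection $\sum_j\ket j\bra{y_j}$, the matrix $\QFT_Q$, and a second diagonal matrix. The diagonal entries lie in $[0,1]$, and we set them to zero at indices $m$ and above. Round $\alpha_\nu$ and $\eta_j^\nu$ to dyadic numbers, and use the approximation of $\QFT_Q$. The product becomes encodable, with computable dyadic entries.

Finally, keep only the summands with $\nu\le c$. The rest contribute at most $2^{-c-1}$ to each entry. To obtain the weights, average over strings of length $c+1$: use the $\nu$-th product for a string that starts with $0^\nu1$, and the zero matrix for the all-zero string. If all roundings use $c+O(\log q)$ bits, every entry is within $2^{-c}$ of $\gamma\,e(jk/m)$.
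\end{proof}

\end{document}
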